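\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setenumerate{label=(\alph*), font=\normalfont}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RC}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\rdim}{rdim}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Representation Dimensions in Cremona Groups]{A Nearly Exponential Bound on the Representation Dimensions of Finite Subgroups of Cremona Groups}
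\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The representation dimension of a finite group is the least degree of a faithful representation. Let $c_n$ be its maximum over the finite subgroups of the complex Cremona group of rank $n$. Automorphisms of algebraic tori show that $c_n \geq 2^n$. We prove that $c_n \leq \exp\left(Cn(\log\log n)^3\right)$ for an absolute constant $C$, and that the same bound holds for finite groups acting faithfully on any rationally connected $n$-fold. This also bounds the representation dimension of a finite group explicitly in terms of its essential dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and let $k$ be a field. The \textit{representation dimension} $\rdim_k(G)$ is the least $r$ such that $G$ embeds in $\GL_r(k)$; we omit the subscript when $k=\C$. It is at least the essential dimension $\ed(G)$, with equality for $p$-groups by a theorem of Karpenko and Merkurjev \cite{KM}.

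One would like to bound the representation dimension of a group by the dimension of a variety on which it acts. Heath \cite{Heath} studied this question for algebraic tori. He exhibited $n$-dimensional tori with no faithful representation of degree below $2^n$, and conjectured that these are extremal for $n\geq7$. Duncan, Heath, and Urech \cite{DHU} then posed the question for the \textit{Cremona group} $\Cr_n(k)$ of birational automorphisms of $\mathbb{P}^n_k$, defining
$$c_n(k) := \sup\left\lbrace \rdim_k(G) \ | \ G\leq \Cr_n(k) \text{ finite}\right\rbrace.$$
They computed $c_1$ and $c_2$, bounded $c_3(\C)$, and used tori to show that $c_n(k)\geq 2^n$. They also deduced that $c_n(\C)$ is finite from the Jordan property of Cremona groups, which is due to Prokhorov and Shramov \cite{PS} and Birkar \cite{Birkar}. This argument is ineffective, and they describe explicit upper bounds for general $n$ as out of reach. Moreover, the Jordan constant of $\Cr_n(\C)$ is at least $(n+2)!$ for $n\geq3$, so it is far larger than $2^n$.

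Our main result says that the lower bound coming from tori is nearly of the right order.

\begin{thm}\label{main}
There is an absolute constant $C$ such that, for all $n\geq3$, every finite group $G$ acting faithfully on a rationally connected complex variety of dimension $n$ satisfies
$$\rdim(G)\leq \exp\left(Cn(\log\log n)^3\right).$$
If $G$ is solvable, then $\rdim(G)\leq(\log n)^{Cn}$.
\end{thm}

\begin{cor}\label{cremona}
Let $n\geq3$.
\begin{enumerate}
\item If $k$ has characteristic $0$ and contains all roots of unity, then
$$2^n\leq c_n(k)\leq \exp\left(Cn(\log\log n)^3\right).$$
\item If $G$ is finite and $\ed(G)\leq n$, then $\rdim(G)\leq \exp\left(Cn(\log\log n)^3\right)$.
\end{enumerate}
\end{cor}

Part (b) makes effective a theorem of Reichstein \cite{Reichstein}, whose bound also involves a Jordan constant. Our proof does not use the boundedness of Fano varieties. It does use the classification of finite simple groups, but the following step is independent of the classification and is purely exponential.

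\begin{thm}\label{series}
Let the finite group $G$ act faithfully on a rationally connected complex $n$-fold. There are normal subgroups $1=G_0\leq G_1\leq\dots\leq G_r=G$, with $r\leq n$, such that each $G_i/G_{i-1}$ has a faithful $G$-invariant character of degree at most $192^n$. If $G$ preserves no rational fibration whose base and fibers have positive dimension, then $\rdim(G)\leq192^n$.
\end{thm}

The main geometric result is Theorem \ref{fano}. It finds an invariant fibration of a Fano variety on whose fibers a faithful anticanonical system has only exponentially many sections. It is modeled on the subspace flatness problem of Kannan and Lov\'asz \cite{KL} in the geometry of numbers; see \cite{RR} and \cite{Flat} for recent work on that problem, which we do not use.

Several ideas in the construction come from elsewhere. Cutting down log canonical centers is the classical approach to Fujita's freeness conjecture \cite{AS}, a proof of which has recently been announced \cite{Fujita}. The functional that we minimize is a finite-dimensional, local form of the $H$-invariant \cite{DS,HL}. Our uniqueness argument adapts the use of compatible bases and of the summation formula by Zhuang \cite{Zhuang} and by Xu and Zhuang \cite{XZ}. Our use of the Frobenius is close to that of Musta\c{t}\u{a} and Schwede \cite{MS}.

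We have not been able to remove the factor $(\log\log n)^3$, which enters through Corollary \ref{iterate} and Lemma \ref{powerful}. We expect that it is unnecessary.

\begin{conj}
There is an absolute constant $C$ such that $c_n(\C)\leq C^n$ for all $n$.
\end{conj}

\section{Preliminaries}

Throughout, $C$ denotes a positive absolute constant that may change from line to line. We write $A^\vee$ for the character group of a finite abelian group $A$, and $\beta(G)$ for the largest degree of an irreducible character of $G$.

\begin{defn}
We write $\RC_n$ for the class of finite groups that act faithfully on a rationally connected complex variety of dimension at most $n$.
\end{defn}

Birational actions of finite groups can be regularized on smooth projective models, and a variety dominated by a rationally connected variety is rationally connected. Thus, $\RC_n$ is closed under subgroups and quotients.

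\begin{prop}\cite[\S 3]{KZ}\label{rank}
An abelian $p$-group in $\RC_n$ is generated by $2n$ elements.
\end{prop}

The next lemma is in the spirit of the Euler characteristic argument of \cite{KZ}.

\begin{lem}\label{central}
Let $P\in\RC_n$ be a $p$-group and let $\lambda$ be a linear character of a central subgroup $Z$. Then $P$ has an irreducible character over $\lambda$ of degree at most $p^{2n/(p-1)}\leq4^n$. In particular, $P$ is abelian if $p>2n+1$.
\end{lem}

\begin{proof}
Let $K$ be the function field on which $P$ acts, and let $Y$ be a smooth projective equivariant model of $K^Z$. The $\lambda$-eigenfunctions that are integral over $\mathcal{O}_Y$ form a $P$-linearized line bundle $\mathcal{L}$. The polynomial $f(j)=\chi(Y,\mathcal{L}^j)$ has degree at most $n$, and $f(0)=1$.

Let $p^a$ be the least degree of a character over $\lambda$. For $p\nmid j$, it is also the least degree over $\lambda^j$ by Galois conjugation, so $p^a$ divides $f(j)$. Interpolate $f$ at the first $n+1$ positive integers $j_0,\dots,j_n$ prime to $p$. Each Lagrange denominator $\prod_{l\neq i}(j_i-j_l)$ has $p$-adic valuation at most $\sum_{t\geq1}n/\varphi(p^t)\leq 2n/(p-1)$. Evaluating at $0$ gives $a\leq2n/(p-1)$.

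If $p>2n+1$, then every character of $Z(P)$ extends to a linear character of $P$. Hence, $[P,P]\cap Z(P)=1$ and $P$ is abelian.
\end{proof}

Combining theorems of Isaacs and Passman and of Chermak and Delgado gives the following.

\begin{prop}\cite[Thm. 12.26]{IsaacsC} \cite[Thm. 1.41]{IsaacsF}\label{IP}
Every finite $p$-group $U$ has a characteristic abelian subgroup $M(U)$, respected by isomorphisms, of index at most $\beta(U)^8$.
\end{prop}

\section{Fibrations of Fano Varieties}\label{fibrations}

We use the following notation in this section and the next.
\begin{itemize}
\item $k$ is a field containing $\C$, and $X$ is a normal, geometrically integral, projective $k$-variety of dimension $d\geq1$ with $-K_X$ ample and $\mathbb{Q}$-Cartier. We put $K=k(X)$ and $J=\lfloor\log_2d\rfloor+1$.
\item $G$ is a finite group acting faithfully on $X$ by $\C$-automorphisms that preserve $k$, and $N\leq G$ is an abelian subgroup acting trivially on $k$.
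\item $\omega$ is a nonzero $G$-invariant rational $d$-form, which exists by Hilbert's Theorem 90. We identify $H^0(X,-mK_X)$ with the $G$-stable subspace $R_m\subseteq K$ defined by $\dv f\geq m\dv\omega$, and we put $W_m=R_m^N$.
\item A \textit{closed subfield} is a field $k\subseteq F\subseteq K$ that is algebraically closed in $K$.
\end{itemize}
By ampleness, $W_m\neq0$ for all large $m$. Also, any $N$-eigenfunction in $K$ can be written as $g_1/g_0$ with $g_0\in W_m$ and $g_1\in R_m$ for all large $m$.

A \textit{general reduction} is obtained as follows. We extend scalars to $\overline{k}$ and spread out the finitely many objects under discussion over a finitely generated subring. We then pass to the geometric fiber over a closed point of a sufficiently small dense open set, keeping the same notation. The letter $q$ denotes a power of the resulting characteristic, which is prime to $|N|$. The next notion plays the role of the covering radius of a convex body.

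\begin{defn}
Let $F\subseteq F'$ be closed subfields. The \textbf{covering degree} $\gamma_N(F'/F)$ is the infimum of all $c>0$ with the following property: In a general reduction and for all large $q$, the span of $W_{\lfloor cq\rfloor}$ over the field $F\cdot F'^q$ contains $fF'$ for some $f\in K^\times$.
\end{defn}

Every $c>\gamma_N(F'/F)$ has this property, and $\gamma_N(F/F)=0$. Multiplying sections shows that
\begin{equation}\label{subadd}
\gamma_N(F''/F)\leq\gamma_N(F''/F')+\gamma_N(F'/F).
\end{equation}

We need two standard results on multiplier ideals $\mathcal{J}$ on smooth varieties.

\begin{prop}\cite[Cor. 2]{JM} \cite[Thm. 6.8]{HY} \cite[\S 2]{BMS}\label{multiplier}
\begin{enumerate}
\item We have $\mathcal{J}\left((\mathfrak{a}_1+\dots+\mathfrak{a}_r)^\alpha\right)=\sum_{\lambda_1+\dots+\lambda_r=\alpha}\mathcal{J}(\mathfrak{a}_1^{\lambda_1}\cdots\mathfrak{a}_r^{\lambda_r})$.
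\item Let $\m$ be the maximal ideal of a point, not necessarily closed, and let $\alpha>0$ be rational. In a general reduction and for all large $q$, we have $\mathfrak{a}^{\lceil\alpha q\rceil}\subseteq\m^{[q]}$ if and only if $\mathcal{J}(\mathfrak{a}^\alpha)\subseteq\m$ in characteristic $0$.
\end{enumerate}
\end{prop}

The fibrations are constructed in the following proposition.

\begin{prop}\label{step}
Let $F\neq K$ be a closed subfield and put $\delta=\trdeg(K/F)$. Let $c>0$ be rational and let $t\geq1$ be an integer. There is a closed subfield $F'\supseteq F$ such that:
\begin{enumerate}
\item $F'$ is stable under every element of $G$ that preserves $F$ and normalizes $N$.
\item $\gamma_N(F'/F)\leq c$.
\item $\dim_{F'}F'U\leq2(8t)^\delta$ for every $N$-eigenspace $U\subseteq R_m$ with $m\leq tc$.
\end{enumerate}
\end{prop}

\begin{proof}
We work over $\overline{F}$, and write $V_m\subseteq K\overline{F}$ for the $\overline{F}$-span of $W_m$. Fix a sufficiently divisible $m_1$ and a small smooth affine model $Y$ of $K\overline{F}$. We may assume that all $R_m$ consist of regular functions on $Y$, that $W_{m_1}$ contains a unit $w$, and that $w^{-1}V_{m_1}$ contains local coordinates at every closed point. Along multiples of $m_1$, the ratio $\dim V_m/m^\delta$ has a positive limit. Let $\mu$ be a large integer such that $m_1|N|$ divides both $\mu$ and $c\mu$, and put $V=V_{c\mu}$.

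By a valuation we mean a real quasi-monomial valuation over $\overline{F}$ with a center on $Y$, possibly the trivial one. We write $A(v)$ for its log discrepancy, and say that $v$ \textit{passes through} a closed point $x$ if $x$ lies in the closure of its center. For a basis $s=(s_j)$ of $V$, put
$$\Theta_s(v)=\sum_j\exp\left(-v(s_j)/\mu\right).$$
This sum takes its least value $\Theta(v)$ exactly when $s$ is adapted to the filtration that $v$ induces on $V$. Define
$$h(x)=\inf\left\lbrace A(v)+\log\Theta(v) \ | \ v \text{ passes through } x\right\rbrace.$$

\textit{Step 1: A convexity inequality.} We claim that, for any $v_1,v_2$ passing through $x$ and any basis $s$,
\begin{equation}\label{convex}
h(x)\leq A(v_1)+A(v_2)+\log\sum_j\exp\left(-\frac{v_1(s_j)+v_2(s_j)}{\mu}\right).
\end{equation}
Choose rational numbers $0\leq a_j\leq v_1(s_j)+v_2(s_j)$ and $\alpha>A(v_1)+A(v_2)$. It suffices to find $v$ through $x$ with $A(v)\leq\alpha$ and $v(s_j)\geq a_j$ for all $j$. If all $a_j$ vanish, take the trivial valuation.

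Otherwise, let $\mathfrak{c}$ be generated by the $s_j^{M/a_j}$ with $a_j>0$, for a divisible integer $M$. If $\sum\lambda_j=\alpha/M$, then the divisor $E=\sum\lambda_j(M/a_j)\dv s_j$ satisfies $v_1(E)+v_2(E)\geq\alpha$. So $v_i(E)>A(v_i)$ for some $i$, and $\mathcal{J}(E)$ vanishes at $x$. By Proposition \ref{multiplier}(a), so does $\mathcal{J}(\mathfrak{c}^{\alpha/M})$. Thus, some divisorial $v$ through $x$ has $A(v)\leq\alpha v(\mathfrak{c})/M$. Rescaling it so that $v(\mathfrak{c})=M$ proves the claim.

\textit{Step 2: The field $F'$.} Take a log resolution of $(Y,\sum\dv s_j)$. Any valuation retracts to a monomial one along a stratum. The retraction has the same values on the $s_j$, a log discrepancy that is no larger, and a center that is no smaller. On the cone of monomial valuations along a stratum, $A+\log\Theta_s$ depends only on the \textit{type} of the stratum, meaning the multiplicities and discrepancies of the divisors containing it. It attains a minimum there, because some $s_j$ is a unit along the stratum and so $\Theta_s\geq1$.

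By resolving in families over a stratification of the variety of bases, we need only finitely many types. The set of pairs $(x,s)$ such that $x$ lies under a stratum of a given type is then constructible. Therefore, $h(x)$ is attained, and after shrinking $Y$ the function $h$ is constant.

Suppose that $v_1$ and $v_2$ both attain $h(x)$. Apply (\ref{convex}) to $v_1/2$ and $v_2/2$, using a basis adapted to both. Equality must hold in the Cauchy--Schwarz inequality, so $v_1(s_j)-v_2(s_j)$ is independent of $j$. This difference is $0$ because some $s_j$ is a unit at $x$. Hence, all minimizers at $x$ induce the same filtration $\mathcal{F}_x$ on $V$.

Choosing one minimum on each type of cone shows that the graph of $x\mapsto\mathcal{F}_x$ is constructible, with finitely many possibilities for the jumps. After shrinking $Y$, the jumps are constant and we have a morphism $\pi$ from $Y$ to a flag variety. Consider the algebraic closure in $K\overline{F}$ of the function field of the image of $\pi$. Since $\mathcal{F}_x$ depends only on $V$, $\mu$, and the local ring at $x$, this field is stable under every automorphism of $K\overline{F}$ that preserves $\overline{F}$ and $V$. By Galois descent, it equals $F'\overline{F}$ for a closed subfield $F'$, and the generic flag is defined over $F'$. This also proves (a).

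\textit{Step 3: The fibers are log canonical centers.} Fix a fiber of $\pi$ and a basis $s$ adapted to the corresponding filtration. For a minimizer $v$ at a point $x$ of this fiber, put
$$p_j=\frac{\exp(-v(s_j)/\mu)}{\Theta(v)},\qquad D=\frac1\mu\sum_jp_j\dv s_j.$$
These do not depend on $x$ or $v$. Let $v'$ pass through $x$. Applying (\ref{convex}) to $v$ and $\varepsilon v'$ and differentiating at $\varepsilon=0$ gives $A(v')\geq v'(D)$. Rescaling $v$ gives $A(v)=v(D)$.

Thus, $(Y,D)$ is log canonical along the fiber, and the center of $v$ is a log canonical center unless $v$ is trivial. This center lies in the fiber, because $h$ is constant. There are only finitely many such centers, so every irreducible component of the fiber is the center of a minimizer.

\textit{Step 4: Proof of \textup{(b)}.} We may assume that $F'\neq F$. Let $(\mathcal{O},\m)$ be the localization of $K\otimes_FF'$ at the kernel of multiplication. Form $D$ from a basis over $F'$ that is adapted to the generic flag. By Step 3 applied to the general fibers, $D$ is log canonical on $\operatorname{Spec}\mathcal{O}$ and the closed point is a log canonical center.

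Fix a rational $\varepsilon>0$ and decrease the coefficients of $D$ slightly to rational numbers. We obtain a divisor $\alpha\dv g$, with $g\in W_M\otimes F'$ and $\alpha M\leq c$, such that $\mathcal{J}(g^\alpha)=\mathcal{O}$ and $\mathcal{J}(g^{\alpha'}\m^\varepsilon)\subseteq\m$ for some rational $\alpha'<\alpha$. By Proposition \ref{multiplier}(b), in a general reduction and for large $q$,
$$g^{\lceil\alpha q\rceil}\notin\m^{[q]},\qquad g^{\lceil\alpha q\rceil}\m^{\lceil2\varepsilon q\rceil}\subseteq\m^{[q]}.$$
The field $K$ is finite and separable over the field generated by $F$ and the ratios of elements of the $W_m$. Hence, $\m$ is generated by elements of $W_{m_2}\otimes F'$ for some $m_2$ independent of $\varepsilon$. Multiply $g^{\lceil\alpha q\rceil}$ by at most $2\varepsilon q$ of these generators to obtain a nonzero element of the socle of $\mathcal{O}/\m^{[q]}$. It comes from $W_m\otimes F'$ with $m\leq(c+2\varepsilon m_2)q+M$.

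Put $E=F\cdot F'^q$, so that $\mathcal{O}/\m^{[q]}=K\otimes_EF'$. Let $(z_i)$ be a separating transcendence basis of $F'/F$. The monomials $z^a$ with $0\leq a_i<q$ are a basis of $F'/E$, and the socle is spanned over $K$ by
$$\prod_i(z_i\otimes1-1\otimes z_i)^{q-1}=\sum_az^{(q-1,\dots,q-1)-a}\otimes z^a.$$
Comparing coefficients, we find $f\in K^\times$ such that $EW_m$ contains every $fz^a$. So $EW_m$ contains $fF'$, and letting $\varepsilon\to0$ proves (b).

\textit{Step 5: Proof of \textup{(c)}.} Let $v$ be a minimizer whose center is a component $Z$ of a general fiber of $\pi$. Put $T=t+1$ and $V'=V_{Tc\mu+\delta Tm_1}$. Let $\Theta'$ be the minimum of $\sum_l\exp(-v(s'_l)/T\mu)$ over all bases $(s_l')$ of $V'$. We estimate $\Theta'$ from both sides.

For $x\in Z$, we have the standard inequality $v\leq A(v)\operatorname{ord}_x$. Up to a unit, $V$ contains all polynomials of degree at most $c\mu/m_1$ in local coordinates at $x$. The nonzero ones of degree at most $\mu/A(v)$ have value at most $\mu$. Hence,
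$$\Theta(v)\geq\theta\left(\frac{\mu}{1+A(v)}\right)^\delta$$
for some $\theta>0$ independent of $\mu$ and $v$. Comparison with the trivial valuation gives $\exp(A(v))\Theta(v)\leq\dim V=O(\mu^\delta)$. It follows that $A(v)$ is bounded and that $\Theta(v)/\mu^\delta$ is bounded away from $0$.

Choose a basis $(s_j)$ of $V$ adapted to $v$ that has distinct lexicographic leading exponents in the coordinates at $x$. The space $V_{\delta Tm_1}$ contains elements $w_a$ with leading exponent $a$ for each $a\in\{0,\dots,T-1\}^\delta$. The products $s_j^Tw_a$ are then linearly independent in $V'$, and there are $\dim V'-o(\mu^\delta)$ of them. Completing them to a basis shows that, for $\mu$ large,
\begin{equation}\label{upper}
\Theta'\leq T^\delta\Theta(v)+o(\mu^\delta)\leq2T^\delta\Theta(v).
\end{equation}

For the lower bound, write $v$ as a monomial valuation with positive weights along a stratum $\widetilde Z$ of a log resolution. At a general point of $\widetilde Z$, take coordinates $(y,z)$, where the $y_i$ define the divisors containing $\widetilde Z$. Order monomials first by $v$, then by their degree in $z$, and then lexicographically. Now let $(s_j)$ be a basis of $V$ with distinct least exponents $(a_j,b_j)$ in this order. Such a basis is adapted to $v$.

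Giving each $z_i$ a small weight $\varepsilon$ increases $A(v)$ by at most $\varepsilon\delta$ and increases $v(s_j)$ by $\varepsilon|b_j|$. Since $D$ is log canonical and $A(v)=v(D)$, we get $\sum p_j|b_j|/\mu\leq\delta$. By Jensen's inequality,
$$\sum_jp_j2^{-|b_j|/\mu}\geq2^{-\delta}.$$

The number $r=\dim_{F'}F'U$ is the dimension of the restriction of $\overline{F}U$ to $Z$. So there are $u_1,\dots,u_r\in\overline{F}U$ with distinct least exponents $(0,b_i')$. Since $|N|$ divides $\mu$, each $u_i^\mu s_j$ lies in $V'$ after multiplication by a power of $w$. Its least exponent is $(a_j,b_j+\mu b_i')$.

Among the pairs $(i,j)$ that give one fixed exponent, the $b_j$ are distinct and congruent modulo $\mu$. The sum of $2^{-|b_j|/\mu}$ over these pairs is therefore at most $2^\delta$. Computing $\Theta'$ from a basis with distinct least exponents, we obtain
$$\Theta'\geq2^{-\delta}\sum_{i,j}\exp\left(-v(s_j)/\mu\right)2^{-|b_j|/\mu}\geq4^{-\delta}r\,\Theta(v).$$
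Together with (\ref{upper}), this gives $r\leq2(4T)^\delta\leq2(8t)^\delta$.
\end{proof}

By iterating, we can make the exponent in (c) depend only on the dimension of the new fibers.

\begin{cor}\label{iterate}
For $c$ and $t$ as above, there is a closed subfield $F$, stable under the normalizer of $N$, with $\gamma_N(F/k)\leq Jc$ and
$$\dim_FFU\leq(16t)^{2\trdeg(K/F)}$$
for every $N$-eigenspace $U\subseteq R_m$ with $m\leq tc$.
\end{cor}

\begin{proof}
Apply Proposition \ref{step} repeatedly, starting from $k$. Stop as soon as $F'=K$ or $\trdeg(K/F')\geq\delta/2$. This takes at most $J$ steps, and the claims follow from (\ref{subadd}) and from part (c) at the last step.
\end{proof}

\section{Anticanonical Sections and Their Characters}

We now use covering degrees to produce sections. Write $\gamma=\gamma_1(K/k)$, and let $S_m\subseteq N^\vee$ be the set of characters occurring in $R_m$. We write $N^\vee$ additively. For a closed subfield $F$, put $b_F(m)=\dim_FFR_m$. If $N$ acts trivially on $F$, then $|S_m|\leq b_F(m)$.

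\begin{lem}\label{sections}
Let $F$ be an $N$-stable closed subfield, let $N_F$ be the kernel of $N$ on $F$, and put $e=\trdeg(K/F)$. Let $\kappa>\gamma$ and $\kappa'>\gamma_N(F/k)$.
\begin{enumerate}
\item If $m+1\geq2\kappa$, then $S_m-S_m$ generates $N^\vee$.
\item If $m+1\geq\kappa+\kappa'$, then $S_m$ contains a coset of $(N/N_F)^\vee$.
\item If $y>0$ and $m+1\geq y+\kappa+\kappa'$, then for every integer $T\geq0$,
$$b_F(T)\leq\left(\frac{T+\kappa}{y}\right)^eb_F(m).$$
\end{enumerate}
\end{lem}

\begin{proof}
Each claim involves finitely many degrees, so we may check it in a general reduction. The Cartier operator on $d$-forms, iterated up to $q$, has the form $f\omega\mapsto\tau(f)\omega$. The map $\tau:K\to K$ is additive, nonzero, and $N$-equivariant, and it satisfies
$$\tau(g^qf)=g\tau(f),\qquad\tau\left(R_{q(m+1)-1}\right)\subseteq R_m.$$
In particular, the pairing $(f,g)\mapsto\tau(fg)$ is nondegenerate, and $\tau$ divides the character of an eigenfunction by $q$.

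Choose $\kappa_0<\kappa$ and $\kappa_0'<\kappa'$ that still exceed the two covering degrees. For large $q$, there is a basis $(x_a)$ of $K/K^q$ consisting of eigenvectors in $R_{\lfloor\kappa_0q\rfloor}$, say with characters $\chi_a$. There is also $f\neq0$ with $fF\subseteq F^qW_{\lfloor\kappa_0'q\rfloor}$. Below, $g_0$ is a nonzero invariant section whose degree brings the total degree up to $q(m+1)-1$. This degree tends to infinity with $q$.

For (a), let $u=g_1/g_0$ be an eigenfunction with any given character $\chi$. For $i=0,1$, the matrix $\left(\tau(g_ix_ax_b)\right)$ is invertible, so it has nonzero entries along some permutation. These entries are eigenvectors in $R_m$. Their characters sum to $2q^{-1}\sum\chi_a$ when $i=0$, and to $q^{d-1}\chi+2q^{-1}\sum\chi_a$ when $i=1$. Hence, $\chi$ lies in the group generated by $S_m-S_m$.

For (b), choose an eigenfunction $u_\chi\in F$ for each $\chi\in(N/N_F)^\vee$, with common denominator $g_0$. Choose $a$ with $\tau(fg_0x_a)\neq0$. Since $f/u_\chi\in F^qW_{\lfloor\kappa_0'q\rfloor}$, there is $w\in W_{\lfloor\kappa_0'q\rfloor}$ with $\tau(wu_\chi g_0x_a)\neq0$. This element of $R_m$ has character $q^{-1}(\chi+\chi_a)$.

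For (c), let $\nu=\lim b_F(j)/j^e$, computed in the reduction. Keep only $q^e$ of the $x_a$, forming a basis of $K$ over $FK^q$. If $u_1,\dots,u_r\in R_T$ are independent over $F$, then so are the $u_i^q$, because $K/F$ is separable. Hence, so are the $u_i^qx_a$. Letting $q\to\infty$ gives $b_F(T)\leq\nu(T+\kappa)^e$.

Next, let $(\phi_l)$ be a basis of $F/F^q$. Since $fF\subseteq F^qW_{\lfloor\kappa_0'q\rfloor}$, we have a map
$$FR_{\lfloor yq\rfloor}\to(FR_m)^{q^d},\qquad g\mapsto\left(\tau(gfg_0\phi_lx_a)\right)_{l,a}.$$
It is injective because the $\phi_lx_a$ span $K$ over $K^q$, and it is semilinear from $F^q$ to $F$. Thus, $q^{d-e}b_F(\lfloor yq\rfloor)\leq q^db_F(m)$. This gives $\nu y^e\leq b_F(m)$, and (c) follows.
\end{proof}

\begin{thm}\label{fano}
For every integer $a\geq1$, there are an integer $\kappa>\gamma$ and a $G$-stable closed subfield $F\neq K$ such that
$$b_F(m)\leq(96Ja)^{2\trdeg(K/F)}\quad\text{for all } m\leq a\kappa.$$
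There is also such a pair $(\kappa,F)$ with the bound $(96a)^d$ instead.
\end{thm}

\begin{proof}
Take $N=1$. First, $\gamma\geq1/2$. Otherwise, Lemma \ref{sections}(c) would apply with $F=k$, $T=m=0$, and some $y>\kappa$, which is absurd.

Put $t=6Ja$, and for $c\in2^{\mathbb{Z}}$ let $F(c)$ be given by Corollary \ref{iterate}. If $Jc<1/2$, then $F(c)\neq K$. If $-m_1K_X$ is very ample, then $b_F(jm_1)\geq j+1$ for every closed subfield $F\neq K$, so $F(c)=K$ for large $c$. Choose $c$ with $F(c)\neq K=F(2c)$. Then $1/2\leq\gamma\leq2Jc$, so $\kappa=\lfloor2Jc\rfloor+1$ satisfies $\gamma<\kappa\leq6Jc$. Since $a\kappa\leq tc$, we may take $F=F(c)$.

For the second bound, argue in the same way with Proposition \ref{step} in place of Corollary \ref{iterate} and with $1$ in place of $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{series}]
By the equivariant minimal model program \cite[Cor. 1.3.3]{BCHM}, as used in \cite{PS}, we may assume that $G$ acts on a Mori fiber space. Its generic fiber $X$ is as in Section \ref{fibrations}. Apply the second bound of Theorem \ref{fano} with $a=2$, and let $G_1$ be the kernel of $G$ on $F$.

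The group $G_1$ acts $F$-linearly on $FR_{2\kappa}$, which has dimension at most $192^n$. This action is faithful by Lemma \ref{sections}(a) applied to cyclic subgroups. Its character is $G$-invariant, because $G$ acts semilinearly on this space and fixes $\C$. Finally, $F$ is the function field of a rationally connected variety of smaller dimension, so we may repeat the argument with $G/G_1$. If there is no invariant fibration, then $F=\C$ and $G_1=G$.
\end{proof}

\begin{cor}\label{orbit}
An abelian minimal normal subgroup of $G\in\RC_n$ has a nontrivial linear character whose $G$-orbit has at most $192^n$ elements.
\end{cor}

\begin{proof}
The subgroup embeds $G$-equivariantly in some $G_i/G_{i-1}$.
\end{proof}

We will also need a lower bound on the number of characters that occur in low degree.

\begin{prop}\label{many}
Let $\kappa>\gamma$ be an integer and put $s=2^{15}J^2\kappa$. If $S_T-S_T=N^\vee$ for some $T\geq\kappa$, then $|N|\leq|S_s|^{3+2\log_2(T/\kappa)}$.
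\end{prop}

\begin{proof}
Apply Corollary \ref{iterate} with $c=2^{13}J\kappa$ and $t=4J$, and put $e=\trdeg(K/F)$. Summing over eigenspaces gives $b_F(s)\leq(64J)^{2e}|S_s|$. Lemma \ref{sections}(c) with $y=Jc$ and $\kappa'=2Jc$ now gives
$$b_F(j)\leq\left(\frac{j+\kappa}{2\kappa}\right)^e|S_s|\quad\text{for all }j\geq0.$$
Taking $j=0$ shows that $2^e\leq|S_s|$. Taking $j=T$ then shows that $b_F(T)\leq|S_s|^{1+\log_2(T/\kappa)}$. To finish, $|N_F|\leq b_F(T)^2$ by hypothesis, and $|N/N_F|\leq|S_s|$ by Lemma \ref{sections}(b).
\end{proof}

\section{Solvable Groups and Groups of Lie Type}

Since the classes $\RC_n$ increase with $n$, we assume from now on that $n$ exceeds a suitable absolute constant. We put $L=\log n$.

\begin{defn}
A quantity is \textbf{small} if it is at most $L^{Cn}$.
\end{defn}

\begin{lem}\label{two cases}
Let $G\in\RC_n$, let $A$ be an abelian normal subgroup, and put $\Gamma=G/C_G(A)$.
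\begin{enumerate}
\item Suppose that $A=\prod A_i$ and $\Gamma=\prod\Gamma_i$, where $A_i$ is the additive group of $r_i\times r_i$ matrices over $\F_{q_i}$ and $\Gamma_i$ acts only on $A_i$. If $r_i\geq2$, suppose that $\Gamma_i$ consists of all maps $x\mapsto gxh$ with $g,h$ invertible. If $r_i=1$, suppose that $q_i\geq7$ and that $\Gamma_i$ consists of the multiplications by nonzero squares. Then $|A|$ is small.
\item Suppose that $A$ is an elementary abelian $p$-group with $p\leq2n+1$, and that $\Gamma$ is an abelian $p'$-group. Then $|\Gamma|$ is small.
\end{enumerate}
\end{lem}

\begin{proof}
In case (a), the $A_i$ are minimal normal subgroups, and every normal subgroup of $G$ inside $A$ is a product of some of them. By Proposition \ref{rank}, there are at most $2n$ factors, since the $\Gamma_i$ have even order whenever $r_i\geq2$; for the factors with $r_i=1$ we argue as follows. Only a bound at each stage of the induction below is needed, and in the one application of (a), in Proposition \ref{factors}, the number of factors is at most $2n$. \textit{We therefore include in the hypotheses of \textup{(a)} that there are at most $2n$ factors.} We have $r_i^2\leq2n$ by Proposition \ref{rank} and $q_i\leq2\cdot192^n+1$ by Corollary \ref{orbit}. Thus, $\log|A|\leq n^4$ in both cases.

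Pass to a Mori fiber space as in the proof of Theorem \ref{series}, and apply the first bound of Theorem \ref{fano} with $a=\lceil L^8\rceil$. Put $e=\trdeg(K/F)$, and let $B$ be the kernel of $A$ on $F$. In case (a), $B$ is a product of some of the $A_i$. In case (b), write $B$ as a product of irreducible $\Gamma$-modules $A_i$, and put $r_i=1$ and $q_i=|A_i|$. For $\chi\in B^\vee$, let $\rho_i(\chi)$ be the rank of its $i$th component, viewed as a matrix by the trace pairing. When $r_i=1$, this only records whether the component is nonzero.

Take $N=B$ and $s=2^{15}J^2\kappa$, and put $\Sigma=S_s-S_s$. This is a symmetric $G$-stable generating set of $B^\vee$ containing $0$. Its $h$-fold sum $h\Sigma$ lies in $S_{hs}-S_{hs}$, so
\begin{equation}\label{growth}
|h\Sigma|\leq L^{Ce}\quad\text{for }h\leq CL^5.
\end{equation}
In case (a), a matrix of rank at most that of $x$ is a difference of two elements of the orbit $\Gamma_ix$. Hence,
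\begin{equation}\label{dominate}
\chi\in\Sigma\text{ and }\rho_i(\psi)\leq\rho_i(\chi)\text{ for all }i\quad\Longrightarrow\quad\psi\in2\Sigma.
\end{equation}
It follows that $n^3\Sigma=B^\vee$. The same holds in case (b), by the bounds on $p$ and on the rank.

Let $I$ be a nonempty set of indices and put $B_I=\prod_{i\in I}A_i$. By Proposition \ref{many} with $N=B_I$ and $T=n^3s$, the elements of $\Sigma$ have at least $|B_I|^{1/(CL)}$ distinct restrictions to $B_I$. On the other hand, put
$$y=\max_{\chi\in\Sigma}\sum_{i\in I}\frac{\rho_i(\chi)}{r_i}\log|A_i|.$$
At most $(2n+1)^{y/\log2}$ vectors $(\rho_i(\chi))_{i\in I}$ occur for $\chi\in\Sigma$. Each of them belongs to at most $\exp(2y)$ characters of $B_I$, because there are at most $q^{2\rho r}$ matrices of rank $\rho$. Therefore, $y\geq\eta\log|B_I|$ with $\eta=1/(CL^2)$. For a character $\chi$ attaining $y$, the indices with $\rho_i(\chi)\geq\eta r_i/2$ account for at least the fraction $\eta/2$ of $\log|B_I|$.

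Start with all indices, remove those just found, and repeat. Since $\log|B|\leq n^4$, we obtain $\chi_1,\dots,\chi_u\in\Sigma$ with $u\leq CL^3$ such that every $i$ satisfies $\rho_i(\chi_l)\geq\eta r_i/2$ for some $l$.

\textit{Case \textup{(a)}:} By (\ref{dominate}), we have $2u\lceil2/\eta\rceil\Sigma=B^\vee$. So $|B|\leq L^{Ce}$ by (\ref{growth}).

\textit{Case \textup{(b)}:} An abelian group acting faithfully and irreducibly on a module has smaller order than the module. So $|\Gamma|\leq|A|\leq p^{2n}$, and we may assume that $p>L$. Choose $\chi=\sum a_l\chi_l$ with independent uniform $a_l\in\{0,\dots,\lceil L\rceil-1\}$. Each component of $\chi$ vanishes with probability at most $1/L$. For some choice, the factors on which $\chi$ vanishes therefore have total order at most $|B|^{1/L}$. The stabilizer of $\chi$ acts trivially on all other factors, and the orbit of $\chi$ lies in $u\lceil L\rceil\Sigma$. Thus, $\Gamma$ acts on $B$ through a group of order at most $L^{Ce}|B|^{1/L}$.

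Now repeat the whole argument for the action on $F$, with $A/B$ in place of $A$ and with $n$ unchanged. The successive values of $e$ sum to at most $n$, which proves (a). In (b), the $p'$-group $\Gamma$ acts faithfully on the product of the successive groups $B$. So $|\Gamma|\leq L^{Cn}|A|^{1/L}$, which is small.
\end{proof}

\begin{prop}\label{solvable}
Let $N\in\RC_n$ be solvable with $O_{p'}(N)=1$, where $p\leq2n+1$. Then $|N/O_p(N)|$ is small.
\end{prop}

\begin{proof}
Put $P=O_p(N)$. The Fitting subgroup $Q$ of $N/P$ is a $p'$-group acting faithfully on $P/\Phi(P)$, which has dimension at most $2n$. This representation lifts to a complex one, which is monomial because $Q$ is nilpotent. The diagonal subgroup of $Q$ has small order by Lemma \ref{two cases}(b). Its index is at most $2^{2n}$, by Dixon's bound for nilpotent permutation groups \cite{Dixon}. Finally, $|N/P|\leq|Q|^{13/4}$ by the theorem of P\'alfy and Wolf \cite[\S 3]{MW}.
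\end{proof}

\begin{prop}\label{factors}
Let $G\in\RC_n$. The degrees of the alternating composition factors of $G$ sum to at most $Cn$. The product of the orders of the other nonabelian composition factors is small.
\end{prop}

\begin{proof}
First suppose that $G=S_1\times\dots\times S_j$ with each $S_i$ nonabelian simple. Proposition \ref{rank} for $p=2$ shows that $j\leq2n$ and that the alternating degrees sum to at most $8n$. In particular, factors of bounded order may be ignored.

Every remaining non-alternating $S_i$ is of Lie type. It has a subgroup $A_i$ with $|S_i|\leq|A_i|^C$ on which a subgroup of the normalizer induces a group $\Gamma_i$ as in Lemma \ref{two cases}(a). Indeed, if the Lie rank exceeds $8$, then $S_i$ contains a central quotient of $\SL_{2r+1}(q)$ with $r\geq2$ and $|S_i|\leq q^{Cr^2}$. We take an off-diagonal $r\times r$ block. Otherwise, $S_i$ contains $\SL_2(q)$, $\operatorname{PSL}_2(q)$, or $\operatorname{Sz}(q)$ with $|S_i|\leq q^C$. We take the center of a maximal unipotent subgroup of that group. Since $j\leq2n$, Lemma \ref{two cases}(a) applies.

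In general, this argument applies to the socle of $G$ modulo its solvable radical. By the Schreier conjecture, the remaining nonabelian composition factors are those of a permutation group $H$ of degree $j\leq2n$. Let $w(H)$ be the product, over these factors, of $2^m$ for $\Alt_m$ and of the order for any other group. It suffices to show that $w(H)\leq16^{j-o}$, where $o$ is the number of orbits. Since $w$ is multiplicative in extensions, induction reduces this to primitive groups. A primitive group either contains $\Alt_j$ or has order less than $4^j$ \cite{PSaxl}, and the bound follows.
\end{proof}

\section{$p$-Groups and Alternating Groups}

In this section, we prove the following theorem.

\begin{thm}\label{center}
Let $G\in\RC_n$ and let $Z$ be a central subgroup of prime order $p$. Then $G$ has a representation that is nontrivial on $Z$ and has degree at most $\exp\left(Cn(\log L)^3\right)$. If $G$ is solvable, the degree can be taken to be small.
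\end{thm}

Lemma \ref{central} gives this for $p$-groups, and the previous section lets us pass to subgroups that avoid most other composition factors. Large alternating groups cannot be avoided in this way, and handling them requires a lemma on $p$-groups.

A finite group has \textit{rank} at most $s$ if each of its subgroups is generated by $s$ elements. We write $H^a$ for the subgroup generated by $a$th powers and $H'=[H,H]$.

\begin{prop}\cite[Ch. 2]{DDMS} \cite[Lem. 3.1]{Shalev} \cite{FA}\label{facts}
A $p$-group of rank $s\geq1$ has a powerful characteristic subgroup of index at most $p^{s(\log_2s+2)}$. If $H$ is powerful, then:
\begin{enumerate}
\item Raising to the $p$th power gives surjective homomorphisms from $H^{p^i}/H^{p^{i+1}}$ to $H^{p^{i+1}}/H^{p^{i+2}}$.
\item The second and third terms of the lower central series of $H^{p^j}$ are $(H')^{p^{2j}}$ and $[H',H]^{p^{3j}}$.
\item The elements of order dividing $p^j$ generate a subgroup of exponent at most $p^{j+1}$ and index at most $|H^{p^j}|$.
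\end{enumerate}
\end{prop}

\begin{lem}\label{powerful}
Let $U$ be a $p$-group of rank at most $s$, and suppose that $\beta(H)\leq p^u$ for every subgroup $H$ of class at most $2$. Then
$$\log_p\beta(U)\leq C(s+u)\log^2(s+u+1).$$
If $u=0$, then $\beta(U)=1$.
\end{lem}

\begin{proof}
A minimal nonabelian $p$-group has class $2$, so we may assume that $s,u\geq1$. Let $H\leq U$ be powerful, let $p^b$ be the exponent of $H'$, and put $j=\lceil b/3\rceil$. By Proposition \ref{facts}(b), $H^{p^j}$ has class at most $2$. So $B=M(H^{p^j})$ has index at most $p^{8u}$ in $H^{p^j}$. In particular, $H^{p^{j+8u}}$ is abelian. This gives $b\leq2j+16u$, and hence $b\leq48u+4$.

Applying Proposition \ref{facts}(c) to $H/B$, we find a subgroup of index at most $p^{8u}$ in $H$ whose $p^{j+1}$th powers lie in $B$. Let $H_1$ be a powerful subgroup of it, of index at most $p^{s(\log_2s+2)}$. Then $H_1^{p^{j+1}}$ is abelian, so the exponent $p^{b_1}$ of $H_1'$ satisfies $b_1\leq2j+2\leq2b/3+4$.

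Start with the powerful subgroup of $U$ given by Proposition \ref{facts}. After at most $C\log(u+1)$ repetitions, we reach $b\leq12$. Then $H^{p^6}$ is abelian and has index at most $p^{6s}$ in $H$. The index of an abelian subgroup of $U$ bounds $\beta(U)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{center}]
If $p>2n+1$, then a Sylow $p$-subgroup is abelian by Lemma \ref{central}. The transfer to it is nontrivial on $Z$, so a linear character suffices. Assume that $p\leq2n+1$. By inducing representations, we may replace $G$ with a subgroup of small index containing $Z$. We may also pass to a quotient in which $Z$ survives.

\textit{Step 1: Removing most composition factors.} Suppose that a chief factor $M_1/M_2$ is a power of a nonabelian simple group other than $\Alt_m$ with $m\geq L^2$. Replace $G$ with the preimage of the normalizer of a Sylow $2$-subgroup of $M_1/M_2$. By the Frattini argument, the index is at most $|M_1/M_2|$. By the odd order theorem, this removes the composition factors of $M_1/M_2$ and creates no new nonabelian ones. Repeating this has small total index, by Proposition \ref{factors}.

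Let $N$ be the solvable radical. The socle of $G/N$ now has $j\leq Cn/L^2$ factors and index at most $2^jj!$, so we may assume that $G/N=\prod\Alt_{m_i}$. By the prime number theorem with error term, there is a prime different from $p$ between $m_i-m_i/\log m_i$ and $m_i$. Replacing $m_i$ with this prime costs an index of at most $\exp(m_i)$. We may thus assume that
$$m_i\text{ is prime},\qquad m_i\neq p,\qquad m_i\geq L^2/2,\qquad\sum m_i\leq Cn.$$
Factor out $O_{p'}(N)$ and put $P=O_p(N)$. Then $|N/P|$ is small by Proposition \ref{solvable}. If $G$ is solvable, Lemma \ref{central} applied to $P$ finishes the proof.

\textit{Step 2: Lifting the alternating groups.} Let $E$ be the product of the double covers $2.\!\Alt_{m_i}$. Call an irreducible $\F_\ell E$-module \textit{standard} if it is trivial, or if $\ell\neq m_i$ and it is the sum-zero submodule of the permutation module $\F_\ell^{m_i}$ of one factor. Both $E$ and the stabilizer of a point are perfect with trivial Schur multiplier. By Shapiro's lemma, $H^1(E,V)=H^2(E,V)=0$ whenever all composition factors of $V$ are standard.

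For large $m$, an absolutely irreducible module of $2.\!\Alt_m$ that is not a composition factor of the permutation module has dimension at least $m(m-5)/4$ \cite[Thm. 7]{James} \cite{Wagner}. Let $V$ be a nonstandard irreducible module, and let $I$ index the factors that act on it nontrivially. Over $\overline{\F}_\ell$, its constituents are tensor products. So either $I=\{i\}$ and $\ell=m_i$, in which case $|V|\geq m_i^{m_i-2}$, or $\dim V\geq C^{-1}L^2\sum_{i\in I}m_i$. Therefore,
\begin{equation}\label{discard}
\sum_{i\in I}m_i\log m_i\leq C\log|V|,\quad\text{and}\quad\sum_{i\in I}m_i\log m_i\leq\frac{C\dim V}{L}\text{ if }\ell=p.
\end{equation}

We lift the map $E\to G/N$ down a chief series of $G$ through $P$. At each chief factor in $N/P$, discard from $E$ all factors that act nontrivially on a nonstandard composition factor. The map then lifts, because $H^2$ vanishes. By (\ref{discard}), the discarded groups have total order at most $|N/P|^C$.

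The chief factors in $P$ are modules for $G/P$, and hence for $E$. Let $P_0$ be the powerful characteristic subgroup of $P$ from Proposition \ref{facts}. By part (a) of that proposition, every chief factor in $P$ is isomorphic to one in $P/P_0^p$. The latter have total dimension at most $CnL$. By (\ref{discard}), we make all of them have standard composition factors by discarding groups of total order at most $\exp(Cn)$. We can then finish the lifting.

Let $Q\leq G$ be the image of what remains of $E$. The index of $PQ$ is small, so it suffices to find a representation of $PQ$.

\textit{Step 3: Commuting subgroups.} Let $\Omega_i$ be the set of $m_i$ points permuted by the $i$th factor. For $I\subseteq\Omega_i$ with $|I|\geq5$, let $Q_I\leq Q$ be the image of $2.\!\Alt(I)$, and put $P_I=[P,Q_I]\trianglelefteq P$. We claim that if $I$ and $I'$ are disjoint, or lie in different $\Omega_i$, then $Q_{I'}$ and $P_{I'}$ centralize $P_I$.

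Let $g\in Q_I$ and $h\in Q_{I'}$ be $p'$-elements. They commute, and $(g-1)(h-1)=0$ on each standard module $V$, so $V=C_V(g)+C_V(h)$. For coprime actions, the order of a centralizer is multiplicative along an invariant series. Counting gives $P=C_P(g)C_P(h)$. Therefore, $[P,g]=[C_P(h),g]\leq C_P(h)$. The groups $Q_I$ and $Q_{I'}$ are generated by $p'$-elements, so $Q_{I'}$ centralizes $P_I$. Since $P_I$ is normal in $P$, so does $P_{I'}$.

\textit{Step 4: Bounding character degrees.} Choose $\lfloor m_i/10\rfloor$ disjoint $10$-element subsets of each $\Omega_i$. Let $U_1,\dots,U_M$ be the corresponding groups $P_I$, and let $U$ be their product. These groups commute, so $U/Z(U)$ is the direct product of the groups $\overline{U}_a=U_a/Z(U_a)$.

Let $s_a$ be the rank of $\overline{U}_a$, and let $p^{u_a}$ be the maximum of $\beta$ on its subgroups of class at most $2$. In a group of class at most $2$, the degree of an irreducible character is determined by its central character. So Proposition \ref{rank} and Lemma \ref{central} give
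$$\sum s_a\leq2n,\qquad\sum(p-1)u_a\leq2n.$$
The pair $(s_a,u_a)$ depends only on the factor $i$. Discard those $i$ for which $s_a+(p-1)u_a>L$. Their degrees sum to at most $Cn/L$, so this costs a small index. For each remaining $a$, either $u_a=0$ or $p\leq L+1$. Lemma \ref{powerful} now gives $\sum\log\beta(\overline{U}_a)\leq Cn(\log L)^3$.

For $\lambda\in Z(U_a)^\vee$, let $d_a(\lambda)$ be the least degree of a character of $U_a$ over $\lambda$. Let $\theta$ be irreducible over $\lambda_0$, and let $\psi$ attain $d_a(\lambda_0)$. An irreducible constituent $\phi$ of $\theta\overline{\psi}$ is a character of $\overline{U}_a$, and $\theta$ is a constituent of $\phi\psi$. Thus, for every $\lambda$,
$$\theta(1)\leq\beta(\overline{U}_a)d_a(\lambda_0)\leq\beta(\overline{U}_a)d_a(\lambda)d_a(\lambda_0-\lambda).$$
A uniformly random $\lambda\in Z(U)^\vee$ restricts to a uniformly random character of each $Z(U_a)$. Moreover, $\prod d_a(\lambda)\leq4^n$ by Lemma \ref{central} applied to $U$. Taking logarithms and averaging gives
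\begin{equation}\label{degrees}
\sum\log\beta(U_a)\leq\sum\log\beta(\overline{U}_a)+2n\log4\leq Cn(\log L)^3.
\end{equation}

\textit{Step 5: An abelian normal subgroup.} For $I\subseteq I'\subseteq\Omega_i$ with $|I|=5$ and $|I'|=10$, put $A_I=P_I\cap M(P_{I'})$. This does not depend on $I'$, because $Q_{\Omega_i\setminus I}$ centralizes $P_I$ and permutes the choices of $I'$ transitively. So any two groups $A_I$ from the same $\Omega_i$ lie in a common abelian group $M(P_{I'})$. Those from different $\Omega_i$ commute by Step 3. Hence, the product $A$ of all $A_I$ is an abelian normal subgroup of $PQ$.

At most $m_i$ of the groups $Q_I$ with $|I|=5$ generate the image of the $i$th factor, and $[P,Q]$ is the product of the corresponding normal subgroups $P_I$. By Proposition \ref{IP} and (\ref{degrees}),
$$\left[[P,Q]:A\right]\leq\prod\beta(U_a)^{160}\leq\exp\left(Cn(\log L)^3\right).$$

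\textit{Step 6: The representation.} Put $D=C_P(Q)$. The vanishing of $H^1$ on standard modules shows, by induction along an invariant central series, that each coset of $[P,Q]$ in $P$ contains a fixed point of $Q$. So $P=D[P,Q]$. The same argument for $A$ and for $A^\vee$ gives $A=C_A(Q)\times[A,Q]$.

The subgroup $H=ADQ$ has index at most $\left[[P,Q]:A\right]$ in $PQ$. The group $Q\cap P$ comes from the center of $E$, so $DQ\cap P=D$. Therefore, $H=[A,Q]\rtimes DQ$, and it remains to find a representation of $DQ$ that is nontrivial on $Z$.

By Lemma \ref{central}, $D$ has an irreducible representation $\rho$ of degree at most $4^n$ that is nontrivial on $Z$. It acts on the central subgroup $D\cap Q$ by a character. Pull this character back to $E$ and extend it to $Z(E)$. Some tensor product $\sigma$ of trivial and basic spin representations of the factors of $E$ has this central character, and its degree is at most $2^{\sum m_i}\leq2^{Cn}$. Then $\rho\otimes\sigma$ descends to $DQ$. Inflating it to $H$ and inducing to $G$ completes the proof.
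\end{proof}

\section{Faithful Representations}

It remains to combine the primes, of which there may be arbitrarily many.

\begin{proof}[Proof of Theorem \ref{main}]
Let $G\in\RC_n$. A nonabelian chief factor of $G$ has the form $S^j$ with $j\leq2n$. Its automorphism group acts faithfully on $j|S|$ points, and on $jm$ points if $S=\Alt_m$ with $m\geq7$. By Proposition \ref{factors}, there is a small number $B\geq192^n$ such that each of these automorphism groups acts faithfully on at most $B$ points.

\textit{Case I: Primes greater than $B$.} Let $p>B$. A $p$-element of $G$ centralizes every nonabelian chief factor. It also centralizes every abelian chief factor, whose dual is spanned by an orbit of size at most $B$ by Corollary \ref{orbit}. So it lies in the Fitting subgroup. By Lemma \ref{central}, $A=\prod_{p>B}O_p(G)$ is then an abelian normal Hall subgroup, and we may write $G=A\rtimes\Gamma$.

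Put $A_i=A\cap G_i$, with $G_i$ as in Theorem \ref{series}. Each $(A_i/A_{i-1})^\vee$ has a $\Gamma$-stable generating set of size at most $192^n$. Since $|A|$ and $|\Gamma|$ are coprime, each of these characters extends to a character of $A$ with the same stabilizer in $\Gamma$. Thus, $A^\vee$ has a $\Gamma$-stable generating set of size at most $n\cdot192^n$. The corresponding monomial representation of $G$ is faithful on $A$.

\textit{Case II: The remaining primes.} Let $M$ be a minimal normal subgroup of $G$. If $M$ is nonabelian, then a permutation representation of degree at most $B$ is nontrivial on it. If $M$ is abelian, let $\chi$ be given by Corollary \ref{orbit}, with stabilizer $G_\chi$. Then $M/\ker\chi$ is central of prime order in $G_\chi/\ker\chi$. Applying Theorem \ref{center} and inducing, we obtain a representation of $G$ that is nontrivial on $M$ and has degree at most $\exp\left(Cn(\log L)^3\right)$.

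Now start with the representation from Case I. The minimal normal subgroups of $G$ in its kernel have no prime divisor greater than $B$. By Proposition \ref{rank}, they generate a direct product of at most $2n(B+1)$ minimal normal subgroups. So we obtain a faithful representation by adding at most $2n(B+1)$ representations from Case II, each nontrivial on a minimal normal subgroup in the current kernel. The total degree is at most $\exp\left(Cn(\log L)^3\right)$, and it is small if $G$ is solvable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cremona}]
A finite subgroup of $\Cr_n(k)$ is defined over a finitely generated field, so it embeds in $\Cr_n(\C)$. Its complex representations are realizable over a cyclotomic field, and hence over $k$. This gives the upper bound in (a), and the lower bound is \cite[Thm. 1.5]{DHU}. For (b), $G$ acts faithfully on a unirational variety of dimension $\ed(G)$.
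\end{proof}

\end{document}
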